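# Obliquely reflected Brownian motion in higher dimensions: construction, classification and non-uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burdzy, Chen, Marshall and Ramanan proposed defining obliquely reflected Brownian motion in non-smooth domains of $\mathbb R^d$ through its stationary density and its rotation about $(d-2)$-dimensional sets. We carry out this program, for non-tangential reflection, in every bounded domain. In Lipschitz domains we show that it produces every stationary Markov solution of the Skorokhod equation with a measurable, uniformly oblique field. We then show that for $d\ge3$ the reflection field does not determine the process: every smooth bounded domain carries a uniformly oblique field with a continuum of solutions. The same construction disproves uniqueness in law for Cauchy-driven equations with bounded measurable drift.

## 1. Introduction

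Let $D\subset\mathbb R^d$, $d\ge2$, be bounded, open and connected. Obliquely reflected Brownian motion (ORBM) is classically a solution of
$$X_t=X_0+B_t+\int_0^t\gamma(X_s)\,dL_s\in\overline D. \tag{1}$$
Here $B$ is a Brownian motion, and $L$ is continuous, nondecreasing, and increases only when $X\in\partial D$. Solutions are always weak solutions. We write $\mathbf n$ for the inward unit normal and $\delta(x)=\operatorname{dist}(x,\partial D)$. Repeated indices are summed.

### Previous results

Equation (1) is well understood for smooth or piecewise smooth fields under suitable geometric conditions [LS, DI, TW]. Kang and Ramanan [KR] characterize stationary laws in piecewise smooth domains, assuming well-posedness. Normal reflection can be defined in arbitrary domains by Dirichlet forms [Ch]. Antisymmetric coefficients in such forms are known to produce oblique reflection; see, for example, [TT].

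Burdzy, Chen, Marshall and Ramanan [BCMR] treat rough domains and rough fields together, but only in simply connected planar domains, using conformal maps. They show that in the disc a measurable field determines the stationary density and the process. They leave $d\ge3$ open, noting that it is unclear even how to choose consistent reflection directions on approximating surfaces. I know of no subsequent solution.

On a flat boundary, the trace of (1) with $\gamma=\mathbf n+b$ solves
$$dY_t=b(Y_t)\,dt+dC_t, \tag{2}$$
where $C$ is an isotropic Cauchy process. Equation (2) is weakly well posed for bounded continuous $b$ [Ko, CMP]. For $\alpha$-stable noise with $\alpha>1$, bounded measurable drifts are allowed [Ko], and so are many singular ones [KY]. For critical divergence-free drifts there is a well-posed generalized martingale problem [CZ]. To my knowledge, uniqueness for (2) with general bounded measurable $b$ was undecided. The counterexample of Nadirashvili [Na] uses measurable diffusion coefficients, and those of Lü [Lü] use unbounded drifts.

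### New results

**Definition.** *Reflection data* on $D$ consist of a positive harmonic function $h$ with $\int_Dh=1$, a smooth antisymmetric matrix field $A$ on $D$, and a divergence-free field $V\in C_c^\infty(D;\mathbb R^d)$, such that
$$\sup_D|A|/h<\infty,\qquad \partial_iA_{ij}=V_j+\tfrac12\partial_jh. \tag{3}$$

On $\mathcal F=\{u\in H^1_{\rm loc}(D):\int(u^2+|\nabla u|^2)h<\infty\}$ define the *rotation form* $\mathcal A$ and the energy form $\mathcal E$ by
$$\mathcal A(v,u)=\int_D\big(A_{ij}\partial_iv\,\partial_ju+v\,V\cdot\nabla u\big),\qquad \mathcal E(u,v)=\tfrac12\int_Dh\nabla u\cdot\nabla v-\mathcal A(v,u).$$

The field $V$ allows circulation around holes. In the notation of [BCMR], the planar case is $V=0$ and $A_{12}=\mu/2\pi$, and the bound in (3) says that $\|\theta\|_\infty<\pi/2$. Every domain carries many reflection data. For instance, take $h$ positive and harmonic on a ball containing $\overline D$, set $V=0$, and solve (3) by the Poincaré lemma.

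**Theorem A (construction in arbitrary domains).** *Let $(h,A,V)$ be reflection data on $D$. Let $D_k\uparrow D$ be smooth domains with $\operatorname{supp}V\subset D_k\Subset D$. Let $X^k$ be the classical ORBM in $D_k$ with field*
$$\gamma_k=\mathbf n+2A\mathbf n/h .$$

1. *Started in stationarity, or at $x\in D$, the processes $X^k$ converge in law in $C([0,\infty),\mathbb R^d)$. The respective limits $\mathbb P_h$ and $\mathbb P_x$ do not depend on the sequence $D_k$.*
2. *Under $\mathbb P_h$, $X$ is a stationary ergodic Markov process with density $h$ and form $(\mathcal E,\mathcal F)$. It solves the martingale problem for $\frac12\Delta$ on $C_c^\infty(D)$. Under every $\mathbb P_x$, its normalized occupation measures converge a.s. to $h\,dx$.*
3. *For $u,v\in\mathcal F$,*
$$\lim_{t\downarrow0}\frac1{2t}\,\mathbb E_h\big[v(X_0)u(X_t)-u(X_0)v(X_t)\big]=\mathcal A(v,u).$$
*Thus the law $\mathbb P_h$ and the pair $(h,\mathcal A)$ determine each other.*

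The limit in part 3 is the mean rate at which the planar image $(v,u)(X)$ sweeps signed area. Signed area is an integral of winding numbers. In this sense $\mathcal A$ measures rotation about the $(d-2)$-dimensional level sets of $(v,u)$.

Now let $D$ be Lipschitz. A bounded Borel field $\gamma$ on $\partial D$ is *uniformly oblique* if, near each boundary point, there are orthonormal coordinates in which $D=\{x_d>\psi(x')\}$ and
$$\gamma_d\ge\kappa|\gamma'|+c,\qquad\text{with }\kappa>\lambda:=\operatorname{Lip}\psi,\quad c>0. \tag{4}$$
This is the usual condition for oblique derivative problems [Li]. In a smooth domain it holds for $\mathbf n+b$ whenever $b$ is bounded and tangent.

Let $\mathcal H(\gamma)$ be the convex set of probability measures $\pi$ on $\overline D$ for which some finite measure $\nu\ge0$ on $\partial D$ satisfies
$$\tfrac12\int\Delta\varphi\,d\pi+\int\gamma\cdot\nabla\varphi\,d\nu=0\qquad\text{for all }\varphi\in C^\infty(\mathbb R^d). \tag{5}$$

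**Theorem B (classification).** *Let $D$ be Lipschitz and $\gamma$ uniformly oblique. Each $\pi\in\mathcal H(\gamma)$ has a density $h$ that extends to reflection data $(h,A,V)$ whose laws $\mathbb P_h$ and $\mathbb P_x$ solve (1). The map $\pi\mapsto\mathbb P_h$ is a bijection from $\mathcal H(\gamma)$ onto the laws of stationary Markov solutions of (1).*

**Theorem C (existence and non-uniqueness).** *Let $D$ be smooth.*

1. *For every bounded Borel tangent field $b$, the set $\mathcal H(\mathbf n+b)$ is nonempty. Hence (1) has a solution from every $x\in D$.*
2. *If $d\ge3$, there is a Borel tangent field $b$ with $|b|\le5$ such that $\mathcal H(\mathbf n+b)$ contains a nondegenerate segment. From every $x\in D$, equation (1) then has a continuum of solutions with mutually singular laws.*

In part 2 the measures $\nu$ are absolutely continuous, so the non-uniqueness does not come from the values of $b$ on a null set. Theorems B and C together say that the field does not determine the process, while the field and the stationary density do.

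**Theorem D.** *For every $n\ge2$ there is a periodic Borel field $b:\mathbb R^n\to\mathbb R^n$ with $|b|\le5$ such that uniqueness in law fails for (2), for a set of starting points of positive measure.*

Tangential reflection, which [BCMR] allows in the plane, is not treated here. Existence for a prescribed measurable field is proved only in smooth domains. The constant $5$ is not optimized.

## 2. Proof of Theorem A

The form $\mathcal A$ is antisymmetric, and it is bounded on $\mathcal F$ by (3). So $(\mathcal E,\mathcal F)$ is a closed sectorial form on $L^2(h\,dx)$, with $\mathcal E(u,u)=\frac12\int h|\nabla u|^2$. Let $T_t$ be its semigroup and $R_\alpha$ its resolvent. Write $\mathcal E_\alpha(u,v)=\mathcal E(u,v)+\alpha\int uvh$.

**The approximating processes.** Let $\mathcal E^k$ be the same form integrated over $D_k$. Integration by parts and (3) give, for smooth $u,v$,
$$\mathcal E^k(u,v)=-\tfrac12\int_{D_k}hv\,\Delta u-\tfrac12\int_{\partial D_k}hv\;\gamma_k\cdot\nabla u .$$
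The field $\gamma_k$ is smooth and $\gamma_k\cdot\mathbf n=1$. By the classical oblique derivative theory and Itô's formula, the resolvent $R^k_\alpha$ of $X^k$ is that of $(\mathcal E^k,H^1(D_k))$. Since $\mathcal E^k(u,1)=0$, the density $h/\int_{D_k}h$ is stationary.

**Tightness.** We use Davies' method of exponential weights. By (3) and Young's inequality, for $\xi\in\mathbb R^d$,
$$\mathcal E^k(u,ue^{-2\xi\cdot x})\ge-C(1+|\xi|^2)\int_{D_k}u^2e^{-2\xi\cdot x}h,$$
with $C$ independent of $k$. Apply this to $u=T^k_t(e^{\xi\cdot x})$, where $T_t^k$ is the semigroup of $X^k$. Gronwall's inequality and Cauchy–Schwarz give, in stationarity,
$$\mathbb E\,e^{\xi\cdot(X^k_t-X^k_0)}\le e^{C(1+|\xi|^2)t}.$$
Taking $|\xi|=t^{-1/2}$ yields $\mathbb E|X^k_t-X^k_0|^4\le Ct^2$ for $t\le1$. So the stationary laws are tight.

**The limit.** For bounded $f$, the functions $u_k=R^k_\alpha f$ are uniformly bounded and have uniformly bounded energy. Extend $u_k$ and $\nabla u_k$ by zero. Every weak limit in $L^2(h\,dx)$ has the form $(u,\nabla u)$, where $u\in\mathcal F$ and $\mathcal E_\alpha(u,v)=\int fvh$ for all $v\in\mathcal F$. Hence $u=R_\alpha f$. By the local Rellich theorem and boundedness, $u_k\to u$ strongly.

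The resolvents are uniformly bounded on $L^2$. Therefore, for bounded continuous $f_i$, all the expressions
$$\int hf_0\,R^k_{\alpha_1}\big(f_1R^k_{\alpha_2}(\cdots f_m)\big)$$
converge. Up to normalization, these are the Laplace transforms of the finite-dimensional distributions in the time increments. So the limit law is unique, and it is stationary Markov with semigroup $T_t$.

The interior martingale problem passes to the limit. Invariant functions have zero energy and are therefore constant, which gives ergodicity. Part 3 follows from the fact that $t^{-1}\int(u-T_tu)vh\to\mathcal E(u,v)$ on the domain of a closed sectorial form [AFRS].

**Starting at $x$.** Choose an independent random radius with a density in $C_c^\infty(0,\delta(x))$. Let $\tau$ be the exit time from the ball of that radius about $x$. For large $k$, the path up to $\tau$ is Brownian, and $X^k_\tau$ has a fixed density $g\in C_c^\infty(D)$.

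Convergence in stationarity persists after weighting by any bounded measurable function of the initial point, by $L^1(h\,dx)$ approximation. By the strong Markov property, the paths before and after $\tau$ therefore converge jointly. In the limit, the path after $\tau$ has law $(g/h)(X_0)\,\mathbb P_h$. The ergodic theorem gives the claim about occupation measures. ∎

## 3. Proof of Theorem B

Let $(\pi,\nu)$ satisfy (5). By Weyl's lemma, $\pi|_D=h\,dx$ with $h\ge0$ harmonic.

**Lemma 1.** *We have $h>0$ and $\pi(\partial D)=0$. For each $N$ there is $C$ such that, for $y\in D$ and $B=B(y,N\delta(y))$,*
$$\pi(B)+\delta(y)\nu(B)\le C\,\delta(y)^dh(y). \tag{6}$$
*There is also a smooth $\varphi_0$ with $\gamma\cdot\nabla\varphi_0\ge1$ on $\partial D$.*

*Proof.* Center a chart (4) at $x_0\in\partial D$, and rescale a small length $r$ to $1$. Put $a=2+2\kappa$ and
$$\ell(x)=a+\eta(x_d)-\kappa\sqrt{1+|x'|^2}.$$
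Here $\eta$ is smooth, $\eta(s)\le s$, $\eta(s)=s$ for $s\le R$, and $\eta(s)\to-\infty$ as $s\to\infty$.

The set $\{\ell\ge0\}$ is compact, and on it $x_d-\psi(x')\ge(1-\lambda/\kappa)x_d-a$. Fix $R\ge1$ so large that this is at least $1$ when $x_d\ge R$. Then $\ell\ge1$ on $B(0,1)$. By (4), $\gamma\cdot\nabla\ell\ge c$ on $\partial D\cap\{\ell\ge0\}$.

Take $\varphi=\ell_+^m$ with $m$ large. On $\{x_d\le R\}$ we have $|\nabla\ell|\ge1$, so
$$\Delta\varphi=m\ell_+^{m-2}\big((m-1)|\nabla\ell|^2+\ell\Delta\ell\big)\ge\ell_+^{m-2}.$$
The rest of the support of $\varphi$ is bounded and at a fixed distance from $\partial D$. Relation (5) extends to $C^2$ functions. Apply it to $\varphi$, use Harnack's inequality, and undo the scaling:
$$\pi(B(x_0,r))+r\nu(B(x_0,r))\le Cr^dh(x_0+re_d). \tag{7}$$

Harnack chains now give (6) for small $\delta(y)$. A finite cover of $\partial D$ gives it for the remaining $y$. In particular $h>0$.

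Summing (7) over a cover of bounded overlap gives $\pi(\partial D)\le C\int_{\{0<\delta<2r\}}h$, which tends to $0$ with $r$. Finally, a finite sum of the functions $\varphi$, mollified and multiplied by a constant, serves as $\varphi_0$. ∎

For smooth vector fields $\omega$ put
$$J(\omega)=\tfrac12\int_Dh\operatorname{div}\omega+\int\gamma\cdot\omega\,d\nu .$$
By (5), $J$ vanishes on gradients.

**Lemma 2.** *There are reflection data $(h,A,V)$ with*
$$J(\omega)=\int_D(A_{ij}\partial_i\omega_j+V\cdot\omega). \tag{8}$$
*Moreover, each bounded $u\in\mathcal F$ is a limit in $\mathcal F$ of functions in $C^\infty(\overline D)$ bounded by $\|u\|_\infty$.*

*Proof.* We use a one-sided version of de Rham's regularization. Patch the directions $e_d$ of the charts by a partition of unity, and multiply by a large constant, to get a smooth field $W$. By the interior cone property there is $t_0>0$ such that
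$$\Phi(x)=\Phi_{t,z}(x)=x+t(W(x)+z)$$
lies in $D$ and satisfies $\delta(\Phi(x))\ge t$, whenever $x\in\overline D$, $|z|\le1$ and $0<t\le t_0$.

Let $\phi$ be a smooth probability density supported in the unit ball. Define
$$S_tu=\int u(\Phi)\,\phi(z)\,dz,\qquad \widetilde S_t\omega=\int\omega_j(\Phi)\nabla\Phi_j\,\phi(z)\,dz .$$
Then $\widetilde S_t\nabla u=\nabla S_tu$. Differentiation gives Cartan's formula
$$\partial_t\widetilde S_t\omega(x)=\nabla\!\int\omega(\Phi)\cdot\dot\Phi\;\phi(z)\,dz+\int k_t^{ij}(x,y)\,\partial_i\omega_j(y)\,dy,$$
where
$$k^{ij}_t(x,y)=t^{-d}\phi(z)\big(\dot\Phi_i\nabla\Phi_j-\dot\Phi_j\nabla\Phi_i\big)\quad\text{evaluated at } z=\frac{y-x}t-W(x).$$
We have $|k_t|+t|\nabla_xk_t|\le Ct^{-d}$. For $x\in\overline D$, the kernel is supported where $|x-y|\le C_0t$, $y\in D$ and $\delta(y)\ge t$.

We claim that
$$|J(k^{ij}_t(\cdot,y))|\le C\,\frac{h(y)}{\delta(y)}\,\mathbf 1_{\{t\le\delta(y)\}}. \tag{9}$$
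If $t<\delta(y)/2C_0$, the left side equals $\frac12|\int\nabla h\cdot k^{ij}_t\,dx|$, and we use the gradient estimate for positive harmonic functions. For larger $t$, (9) follows from (6).

Set
$$A_{ij}(y)=-\int_0^{t_0}J(k_t^{ij}(\cdot,y))\,dt.$$
This matrix is antisymmetric, and $|A|\le Ch$ by (9). It is smooth in $D$, as one sees by substituting $x=y-t\zeta$ for small $t$.

Next, $J(\widetilde S_{t_0}\omega)=\int V\cdot\omega$ for some $V\in C_c^\infty(D;\mathbb R^d)$. This field is divergence-free because $\widetilde S_{t_0}$ preserves gradients. Applying $J$ to Cartan's formula and integrating in $t$ gives (8). Compactly supported $\omega$ then give the equation in (3).

For the last assertion, the kernel $s_t$ of $S_t$ satisfies $\int_Ds_t(x,y)h(x)\,dx\le Ch(y)$, by (6) and Harnack's inequality. By Jensen's inequality,
$$\int_{\{\delta<\varepsilon\}}\big(|S_tu|^2+|\nabla S_tu|^2\big)h\le C\int_{\{\delta<\varepsilon+C_0t\}}\big(u^2+|\nabla u|^2\big)h .$$
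Also $S_tu\to u$ in $H^1_{\rm loc}$. Hence $S_tu\to u$ in $\mathcal F$. ∎

Taking $\omega=v\nabla u$ in (8) gives, for smooth $u,v$,
$$\mathcal E(u,v)=-\tfrac12\int hv\,\Delta u-\int v\;\gamma\cdot\nabla u\,d\nu. \tag{10}$$

**Lemma 3.** *Let $\mu$ be a finite signed measure on $\partial D$, and let $g_0,g$ be integrable on $D$. If $\int\gamma\cdot\nabla v\,d\mu=\int_D(g_0v+g\cdot\nabla v)$ for all smooth $v$, then $\mu=0$.*

*Proof.* In a chart, mollify $\psi$ to $\psi_\varepsilon$ with $|\psi_\varepsilon-\psi|\le\varepsilon$. Take $\chi$ smooth and supported in the chart, and $\vartheta\in C_c^\infty(\mathbb R)$ with $\vartheta(s)=s$ on $[-2,2]$. Test with
$$v=\varepsilon\chi\,\vartheta\big((x_d-\psi_\varepsilon(x'))/\varepsilon\big).$$
The right side tends to $0$ by dominated convergence. On $\partial D$ we have $\gamma\cdot\nabla v=\chi m_\varepsilon+O(\varepsilon)$, where $c\le m_\varepsilon\le C$ by (4). A weak-* limit $m\ge c$ of $m_\varepsilon$ in $L^\infty(|\mu|)$ satisfies $m\mu=0$ in the chart. ∎

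In particular, $\pi$ determines $\nu$, and hence determines $\mathcal E$ by (10) and density.

### The laws $\mathbb P_h$ and $\mathbb P_x$ solve (1)

The semigroup $T_t$ is Markovian and preserves $h\,dx$, so its adjoint is Markovian too. By Lemma 2 and truncation, $(\mathcal E,\mathcal F)$ is a regular non-symmetric Dirichlet form on $\overline D$.

Apply (10) to $\varphi_0$ and $\sqrt{v^2+\varepsilon}$, and let $\varepsilon\to0$. This gives $\int|v|\,d\nu\le C\|v\|_{\mathcal F}$ for smooth $v$. Thus $\nu$ has finite energy.

We use the Revuz correspondence for the associated Hunt process [MR, Chs. IV, VI; Os, Chs. 3–4]. It provides a positive continuous additive functional $L$, carried by $\partial D$, with the following property. For bounded Borel $g$, the function $U=\mathbb E_\cdot\int_0^\infty e^{-t}g(X_t)\,dL_t$ lies in $\mathcal F$ and solves $\mathcal E_1(U,v)=\int vg\,d\nu$ for smooth $v$.

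By (10), for smooth $\varphi$ and almost every $x$,
$$\varphi(x)=\mathbb E_x\int_0^\infty e^{-t}\Big[(\varphi-\tfrac12\Delta\varphi)(X_t)\,dt-(\gamma\cdot\nabla\varphi)(X_t)\,dL_t\Big].$$
The Markov property then shows that
$$\varphi(X_t)-\tfrac12\int_0^t\Delta\varphi(X_s)\,ds-\int_0^t(\gamma\cdot\nabla\varphi)(X_s)\,dL_s$$
is a $\mathbb P_h$-martingale. Linear and quadratic $\varphi$, together with Lévy's theorem, give (1). The concatenation in Section 2 gives (1) under $\mathbb P_x$.

### There are no other stationary Markov solutions

Let $X$ be one, with marginal $\pi$. Itô's formula for $\varphi_0$ gives $\mathbb EL_1<\infty$. Hence (5) holds with $\nu(g)=\mathbb E\int_0^1g(X)\,dL$, and Lemmas 1–3 apply.

In particular, $X$ spends zero time on $\partial D$. So $B=\int\mathbf 1_D(X)\,dX$, and then $L$, are adapted to the augmented filtration of $X$.

Let $f\in C_c^\infty(D)$, and let $u\in L^\infty$ be the $\alpha$-resolvent of $X$ applied to $f$. It suffices to prove $u=R_\alpha f$.

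The process $M_t=u(X_t)-\int_0^t(\alpha u-f)(X_s)\,ds$ is a martingale. It is $L^2$-continuous by stationarity. Hence $u(X_t)$ has a bounded càdlàg modification $U_t$.

When $X_0$ lies in a fixed compact subset of $D$, we have $X_t=X_0+B_t$ outside an event of probability $o(t)$. Multiply $M_t-M_0$ by $(\varphi/h)(X_0)/t$, with $\varphi\in C_c^\infty(D)$, take expectations, and let $t\to0$. This gives $\alpha u-\frac12\Delta u=f$ in distributions. So we may take $u$ smooth in $D$, and then $U_t=u(X_t)$ whenever $X_t\in D$.

The bracket $[M,B]$ is absolutely continuous in time. By Itô's formula its density is $\nabla u(X_t)$ while $X_t\in D$, hence for almost all $t$. Therefore $\int h|\nabla u|^2\le\mathbb E(M_1-M_0)^2<\infty$, and $u\in\mathcal F$.

For smooth $v$, the product rule for $U_tv(X_t)$ and stationarity give
$$\int h\big[(\alpha u-f)v+\tfrac12u\Delta v+\nabla u\cdot\nabla v\big]+\int\gamma\cdot\nabla v\,d\nu_U=0,$$
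where $\nu_U(g)=\mathbb E\int_0^1U_sg(X_s)\,dL_s$.

Let $\bar u$ be a weak-* limit in $L^\infty(\nu)$ of the approximations $S_tu$ from Lemma 2. By (10),
$$\tfrac12\int hu\Delta v=-\mathcal E(v,u)-\int\bar u\;\gamma\cdot\nabla v\,d\nu .$$
Since $\mathcal E(u,v)+\mathcal E(v,u)=\int h\nabla u\cdot\nabla v$, the last two displays combine to
$$\mathcal E_\alpha(u,v)-\int fvh=\int\gamma\cdot\nabla v\;d(\bar u\nu-\nu_U).$$
By Lemma 3 the right side vanishes. Smooth functions are dense in $\mathcal F$, so $u=R_\alpha f$. ∎

## 4. An entropy bound and existence

From now on, $(M,\Lambda)$ is one of the following:

- the boundary of a smooth $D$, of dimension $n=d-1$, with its Dirichlet-to-Neumann operator;
- the torus $\mathbb R^n/\mathbb Z^n$, with $\Lambda=\sqrt{-\Delta}$.

In both cases $\Lambda$ is a real, self-adjoint, classical pseudodifferential operator with principal symbol $|\xi|$, and its kernel consists of the constants. Put $\mathcal R=-\Lambda^{-1}\operatorname{div}$. This operator has order $0$ and principal symbol $-i\xi/|\xi|$. For $\rho$ of mean $1$,
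$$\Lambda\rho+\operatorname{div}F=0\iff\rho=1+\mathcal RF. \tag{11}$$

Suppose $M=\partial D$ and $0\le\rho\in L^1$ satisfies (11) with $F=b\rho$. Its Poisson integral $h$ satisfies Green's identity
$$\int_Dh\Delta\varphi=-\int_M\rho\,(\partial_{\mathbf n}\varphi+\Lambda\varphi).$$
So $(h\,dx,\frac12\rho\,dS)$ satisfies (5) for $\gamma=\mathbf n+b$. After normalization, **distinct such $\rho$ give distinct elements of $\mathcal H(\mathbf n+b)$.**

**Proposition 4.** *If $\rho\ge0$ and $F$ are smooth, satisfy (11), and $|F|\le K\rho$, then $\int_M\rho\log\rho\le C(M,\Lambda,K)$.*

*Proof.* Work on one component of $M$ on which $\rho\not\equiv0$. There $\rho=\mathcal RF+s$, where $s$ is bounded in $C^\infty$, because $\|F\|_1\le C$ and kernels are smooth off the diagonal. Regard $F$ as taking values in the ambient Euclidean space, and extend $\mathcal R$ by tangential projection.

Let $P_t=e^{-t\sqrt{-\Delta_M}}$, acting componentwise. Put
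$$\rho_t=P_t\rho,\qquad F_t=P_tF,\qquad \Gamma_t=t\,(\nabla,-\sqrt{-\Delta_M})P_t.$$
Then $|F_t|\le K\rho_t$.

Let $0<t\le1$. By subordination, the kernel of $P_t$ is at least $ct(t+|x-y|)^{-n-1}$. By the functional calculus [Ta, Ch. XII], the family $t^jP_t$ is bounded in $\Psi^{-j}$ for each real $j\ge0$, and $t^{-1/2}(P_t-I)$ is bounded in $\Psi^{1/2}$. For $Q$ bounded in $\Psi^0$ and $N$ bounded in $\Psi^{-1}$, this has two consequences.

- **(a)** The kernel of $\Gamma_tQ$ is $O(\min(t^{-n},t|x-y|^{-n-1}))$. Hence $|\Gamma_tQg|\le CP_t|g|$.
- **(b)** The operators $\Gamma_tQ[P_t,\mathcal R]$ and $\Gamma_tNP_t$ are $O(t^{1/2})$ in $\Psi^{-1/2}$. Hence their kernels are $O(t^{1/2}|x-y|^{1/2-n})$.

For a constant vector $\beta$ with $|\beta|\le K$, the operator $g\mapsto g-\mathcal R(\beta g)$ has principal symbol $1+i\beta\cdot\xi/|\xi|$, which never vanishes. Choose a left parametrix $Q_\beta$, bounded in $\Psi^0$, with remainder $N_\beta$, bounded in $\Psi^{-1}$. Then
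$$\rho_t=Q_\beta\mathcal R(F_t-\beta\rho_t)+Q_\beta[P_t,\mathcal R]F+N_\beta P_t\rho+Q_\beta P_ts .$$

Put $a=|\Gamma_t\rho_t|$. By (a) and (b),
$$a\le CP_t|F_t-\beta\rho_t|+t^{1/2}I_0,\qquad a\le C\rho_{2t},$$
where $I_0(x)=C+C\int|x-y|^{1/2-n}\rho(y)\,dy$. This function is independent of $\beta$, and $\|I_0\|_1\le C$.

At each point $x$ we may therefore choose $\beta=F_{2t}(x)/\rho_{2t}(x)$. Cauchy–Schwarz gives, at $x$,
$$\frac{(P_t|F_t-\beta\rho_t|)^2}{\rho_{2t}}\le P_t\Big(\frac{|F_t-\beta\rho_t|^2}{\rho_t}\Big)=P_t\Big(\frac{|F_t|^2}{\rho_t}\Big)-\frac{|F_{2t}|^2}{\rho_{2t}} .$$
For nonnegative numbers, $a\le p+q$ implies $a^2\le p^2+2aq$. With $m(t)=\int|F_t|^2/\rho_t\in[0,C]$, we obtain
$$\int\frac{a^2}{\rho_{2t}}\le C\big(m(t)-m(2t)\big)+Ct^{1/2}. \tag{12}$$

Let $H(t)=\int\rho_t\log\rho_t$. Since $\rho_t$ is harmonic in $(x,t)$, we have $H''=\int|\nabla_{x,t}\rho_t|^2/\rho_t$. So the left side of (12) equals $t^2H''(2t)$.

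Integrate (12) against $dt/t$. The $m$ terms telescope, so $\int_0^2tH''(t)\,dt\le C$. Finally,
$$H(0)=H(2)-2H'(2)+\int_0^2tH''(t)\,dt.$$
The first two terms are bounded because $|\partial_t\rho_t|\le C\rho_t\le C$ at $t=2$. ∎

**Proof of Theorem C(1).** Take uniformly bounded smooth tangent fields $b_k\to b$ almost everywhere. Each classical ORBM with field $\mathbf n+b_k$ has a stationary law, which gives a solution of (5). Testing with $|x|^2$ shows $\nu_k\ne0$. Testing with harmonic functions gives $\Lambda\nu_k+\operatorname{div}(b_k\nu_k)=0$.

This equation is elliptic, so $\nu_k$ is a multiple of a smooth density $\rho_k$ of mean $1$. By Proposition 4, the $\rho_k$ are uniformly integrable. Along a subsequence $\rho_k\rightharpoonup\rho$ in $L^1$, and $b_k\rho_k\rightharpoonup b\rho$ by Egorov's theorem. So (11) holds with $F=b\rho$, and Theorem B applies. ∎

## 5. Two stationary densities for one field

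**Proposition 5.** *Let $n\ge2$. There are a Borel tangent field $b$ with $|b|\le5$ and distinct nonnegative $\rho,\sigma\in L^1(M)$ of mean $1$ such that*
$$\Lambda\rho+\operatorname{div}(b\rho)=0=\Lambda\sigma+\operatorname{div}(b\sigma).$$

The proof is by convex integration, in the Baire category form of Kirchheim [Ki] and De Lellis–Székelyhidi [DS]. We cancel a flux defect by correlating oscillations of the field and the density, as in [MS]. For (11), the admissible oscillations are boundary values of analytic discs. The relaxation is therefore a disc envelope, in the spirit of Poletsky [Po].

### States and discs

A *state* is $Z=(\rho,F,\sigma,G)\in(\mathbb R\times\mathbb R^n)^2$. When $\rho>0$, put
$$b=\frac F\rho,\qquad w=\frac\sigma\rho,\qquad E=\frac{G-wF}\rho,\qquad f(Z)=\rho|E| .$$
The defect $f$ vanishes exactly when $G=b\sigma$. For $|b|<5$ put $r(Z)=|E|/(1-|b|/5)$, and let
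$$\mathcal U_0=\{\rho>0,\ |b|<5,\ |w-1|+4r<\tfrac12\}.$$
This open cone lies in the convex cone
$$\mathcal C=\{\rho>0,\ |F|<5\rho,\ \tfrac12\rho<\sigma<\tfrac32\rho,\ |G|<8\rho\}.$$

A *disc* is a continuous state-valued map $Y$ on $\{\zeta\in\mathbb C:|\zeta|\le1\}$, harmonic in the interior, such that
$$\rho+iF\cdot e\quad\text{and}\quad\sigma+iG\cdot e$$
are holomorphic for some unit vector $e$, its *direction*. Discs remain discs under addition of constants and under Möbius reparametrization. Fejér means approximate any disc uniformly by polynomial discs with the same center $Y(0)$.

Let $\mathcal U_{j+1}$ be the set of centers of discs with boundary values in $\mathcal U_j$. These sets are open and increasing. Their union $\mathcal U$ is an open $O(n)$-invariant cone contained in $\mathcal C$. By compactness and Möbius reparametrization, a disc with boundary values in $\mathcal U$ lies entirely in $\mathcal U$.

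For upper semicontinuous (u.s.c.) $g:\mathcal U\to[0,\infty)$, define
$$\mathsf Tg(Z)=\inf\Big\{\frac1{2\pi}\int_0^{2\pi}g(Y(e^{i\theta}))\,d\theta:\ Y\text{ a disc in }\mathcal U,\ Y(0)=Z\Big\}.$$
Polynomial discs give the same infimum. Constant discs show that $\mathsf Tg\le g$, and translating discs shows that $\mathsf Tg$ is u.s.c. The operator $\mathsf T$ preserves $O(n)$-invariance and $1$-homogeneity.

Thus $f^*=\lim_j\mathsf T^jf$ is u.s.c. and $1$-homogeneous, and $0\le f^*\le f$. By monotone convergence, every disc $Y$ in $\mathcal U$ satisfies
$$f^*(Y(0))\le\frac1{2\pi}\int_0^{2\pi}f^*(Y(e^{i\theta}))\,d\theta. \tag{13}$$

**Lemma 6.** *$f^*=0$ on $\mathcal U$.*

*Proof.* By (13) and induction on $j$, it suffices to treat $\mathcal U_0$. Put
$$\omega(s)=\sup\{f^*(Z):Z\in\mathcal U_0,\ \rho=1,\ r(Z)<s\}.$$
Then $\omega(s)\le s$. We show that $\omega(s)\le\omega(5s/6)$, which forces $\omega=0$.

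Take $Z\in\mathcal U_0$ with $\rho=1$ and $r(Z)<s$. We may assume $E\ne0$. Choose a unit vector $e\perp E$. This is the only use of $n\ge2$.

*Step 1: reset the field to zero.* For $\lambda$ slightly larger than $|b|/5$, write $Z=(1-\lambda)Z'+\lambda Z''$, where
$$Z'=\Big(1,\,0,\,w,\,\frac E{1-\lambda}\Big),\qquad Z''=\Big(1,\,\frac b\lambda,\,w,\,\frac{wb}\lambda\Big).$$
Then $f(Z'')=0$, and $r(Z')=|E|/(1-\lambda)$ is as close to $r(Z)$ as we wish. So we can arrange $Z'\in\mathcal U_0$ and $r(Z')<s$. Every nonzero combination $pZ'+qZ''$ with $p,q\ge0$ has the same $w$, has $|b|<5$, and has $r\le r(Z')$. It therefore lies in $\mathcal U_0$.

Put $\tau=b\cdot e/\lambda$. For such a combination,
$$\rho+iF\cdot e=p+q(1+i\tau),\qquad \sigma+iG\cdot e=w\,\big(p+q(1+i\tau)\big).$$
We choose positive harmonic functions $p,q$ on the open unit disc as follows.

- If $\tau\ne0$, let $p+q(1+i\tau)$ be a conformal map onto the sector spanned by $1$ and $1+i\tau$, with $p(0)=1-\lambda$ and $q(0)=\lambda$. The sector has opening less than $\pi/2$, so this map lies in the Hardy space $H^1$.
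- If $\tau=0$, let $q$ be the harmonic measure of an arc of length $2\pi\lambda$, and let $p=1-q$.

In both cases $p$ and $q$ converge radially, almost everywhere and in $L^1$. At almost every boundary point exactly one of the two limits is zero.

Apply (13) to the discs $p(t\zeta)Z'+q(t\zeta)Z''$ and let $t\uparrow1$. Upper semicontinuity, homogeneity and the bound $f^*\le C(p+q)$ give
$$f^*(Z)\le(1-\lambda)f^*(Z')+\lambda f^*(Z'')\le f^*(Z').$$

*Step 2: shrink the defect.* Write $Z'=(1,0,w,E')$, and put $a=\frac23|E'|$. Consider the boundary values
$$\rho=1,\qquad F=3\cos\theta\,\frac{E'}{|E'|},\qquad\sigma=w+a\cos\theta,\qquad G=\sigma F+a\sin\theta\;e .$$
Here $\rho+iF\cdot e=1$ and $\sigma+iG\cdot e=w+ae^{i\theta}$, so the harmonic extension is a disc. The mean of $G$ is $\frac32aE'/|E'|=E'$, so its center is $Z'$.

Since $\frac45|\sin\theta|+\frac35|\cos\theta|\le1$, its boundary values satisfy
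$$r=\frac{a|\sin\theta|}{1-\frac35|\cos\theta|}\le\frac54a=\frac56|E'|<\frac56s.$$
They also satisfy
$$|\sigma-1|+4r\le|w-1|+\tfrac23|E'|+\tfrac{10}3|E'|=|w-1|+4r(Z')<\tfrac12 ,$$
so they lie in $\mathcal U_0$. By (13), $f^*(Z')\le\omega(5s/6)$. ∎

### Realizing discs by solutions

A *subsolution* is a smooth quadruple $Z=(\rho,F,\sigma,G)$ on $M$, with $F,G$ tangent, such that
$$\rho=1+\mathcal RF,\qquad\sigma=1+\mathcal RG,\qquad Z(x)\in\mathcal U\ \text{ for all }x.$$
The last condition is read in any orthonormal frame.

**Lemma 7.** *Let $g\ge0$ be u.s.c. and $O(n)$-invariant on $\mathcal U$. Let $Z$ be a subsolution and $\varepsilon>0$. Every weak $L^1$ neighborhood of $Z$ contains a subsolution $\widetilde Z$ with*
$$\int g(\widetilde Z)<\int\mathsf Tg(Z)+\varepsilon.$$

*Proof.* Choose a continuous function $q>\mathsf Tg(Z(\cdot))$ with $\int q<\int\mathsf Tg(Z)+\varepsilon/2$. For each $x_0\in M$, choose a polynomial disc $Z(x_0)+Y(\zeta)$ in $\mathcal U$, with $Y(0)=0$, on whose boundary the mean of $g$ is less than $q(x_0)$.

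Take a smooth phase $\Theta$ near $x_0$ whose gradient at $x_0$ is the direction of this disc. Transport $Y$ using a smooth orthonormal frame that contains $e(x)=\nabla\Theta/|\nabla\Theta|$. On a small closed ball about $x_0$, the discs $Z(x)+Y(x,\zeta)$ lie in $\mathcal U$, and their boundary means of $g$ are less than $q(x)$.

From a finite cover we obtain disjoint open sets $O_l$, covering almost all of $M$, each with such a pair $(Y_l,\Theta_l)$. Take cutoffs $\chi_l\in C_c^\infty(O_l;[0,1])$, and set
$$Z_N(x)=Z(x)+\sum_lY_l\big(x,\chi_l(x)e^{-iN\Theta_l(x)}\big).$$
All values lie in a compact subset of $\mathcal U$ that is independent of $N$ and of the cutoffs.

We check the equations. By holomorphy, if the $F$-component of $Y_l$ is $\sum_{k\ge1}\operatorname{Im}(c_k\zeta^k)$, then its $\rho$-component is $\sum_{k\ge1}\operatorname{Re}(c_k\cdot e\,\zeta^k)$. Put $\zeta=\chi_le^{-iN\Theta_l}$. The standard expansion of a pseudodifferential operator on an oscillating function gives
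$$\mathcal R(c_k\zeta^k)=i\,(c_k\cdot e)\,\zeta^k+O(1/N)$$
uniformly on $M$. Taking imaginary parts gives $\rho_N=1+\mathcal RF_N+O(1/N)$. The same holds for $\sigma_N$ and $G_N$.

Replace $\rho_N$ and $\sigma_N$ by $1+\mathcal RF_N$ and $1+\mathcal RG_N$. For large $N$ this gives subsolutions $\widetilde Z_N$, and $\widetilde Z_N\rightharpoonup Z$. By equidistribution of the phases and upper semicontinuity,
$$\limsup_N\int g(\widetilde Z_N)\le\int q+C\,\Big|M\setminus\bigcup_l\{\chi_l=1\}\Big| .$$
Choose the cutoffs so that the last term is less than $\varepsilon/2$. ∎

### Proof of Proposition 5

Let $\mathcal X$ be the weak $L^1$ closure of the set of subsolutions. Since $\mathcal U\subset\mathcal C$, Proposition 4 shows that the subsolutions are uniformly integrable. So $\mathcal X$ is weakly compact and metrizable.

Apply Lemma 7 successively with $g=\mathsf T^{j-1}f,\dots,\mathsf Tf,f$. By Lemma 6, $\int\mathsf T^jf(Z)\to0$ for every subsolution $Z$. Consequently, every $Z\in\mathcal X$ is a weak limit of subsolutions $Z_k$ with $\int f(Z_k)\to0$.

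The identity map from $\mathcal X$ into $L^1$ with its norm topology is the pointwise limit of the continuous maps $Z\mapsto P_{1/j}Z$. By Baire's theorem, its points of continuity are dense.

The relatively open set $\{Z\in\mathcal X:\rho\ne\sigma\}$ is nonempty. Indeed, it contains $(1,0,1+\varepsilon\mathcal RG_0,\varepsilon G_0)$ whenever $G_0$ is smooth, $\operatorname{div}G_0\not\equiv0$, and $\varepsilon$ is small. Choose a point of continuity $Z$ in this set.

For this $Z$, the sequence $Z_k$ converges **strongly** in $L^1$. Hence, almost everywhere, $Z\in\overline{\mathcal C}$, and $f(Z)=0$ where $\rho>0$. Where $\rho=0$, all components of $Z$ vanish. Set $b=F/\rho$ on $\{\rho>0\}$ and $b=0$ elsewhere. Then $|b|\le5$, $F=b\rho$ and $G=b\sigma$, after modification on a null set. Both linear equations pass to the limit. ∎

**Proof of Theorem C(2).** By Proposition 5 and the observation after (11), the convex set $\mathcal H(\mathbf n+b)$ has two distinct elements. By Theorem B, each element gives a solution of (1) from each $x\in D$. By Theorem A(2), these solutions have different almost sure limiting occupation measures. Their laws are therefore mutually singular. ∎

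## 6. Proof of Theorem D

Apply Proposition 5 on the torus. Let $Z_k\to Z$ be the strongly convergent subsolutions from its proof.

Let $Y^k$ and $\widehat Y^k$ solve (2) with the smooth periodic drifts $F_k/\rho_k$ and $G_k/\sigma_k$. These drifts are bounded by $16$. By (11), the projected processes on the torus have invariant densities $\rho_k$ and $\sigma_k$.

Start **both** processes with density $\rho_k$ on $[0,1)^n$. Since $\rho_k\le2\sigma_k$, their projected marginals are bounded at all times by $\rho_k$ and $2\sigma_k$, respectively.

The drift integrals are uniformly Lipschitz in time. So the triples consisting of the initial point, the noise and the drift integral converge in law along a subsequence. We obtain $Y=Y_0+C+I$, where $I$ is Lipschitz and $C$ is a Cauchy process in the joint filtration. The same holds for $\widehat Y$.

For continuous periodic $\beta$,
$$\mathbb E\Big|I_t-\int_0^t\beta(Y_s)\,ds\Big|\le t\lim_k\|F_k-\beta\rho_k\|_1=t\,\|(b-\beta)\rho\|_1 .$$
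The projected marginals of $Y$ equal $\rho$. Letting $\beta\to b$ in $L^1(\rho\,dx)$ shows that $Y$ solves (2). The same argument, using $G_k$, $\sigma_k$ and the marginal bound $2\sigma$, shows that $\widehat Y$ solves (2) with the same $b$. Both have initial density $\rho$.

The Lévy measure of $C$, projected to the torus, dominates $c\,dx$ for some $c>0$. So each projected process is resampled uniformly at rate $c$. Coupling at the first resampling shows that the projected law of $\widehat Y^k_t$ is within $e^{-ct}$ of $\sigma_k\,dx$ in total variation. This bound passes to the limit.

Thus the projected law of $\widehat Y_t$ tends to $\sigma\,dx$, while that of $Y_t$ is always $\rho\,dx$. The two solutions have different laws. Conditioning on the initial point gives the theorem. ∎

## References

- [AFRS] S. Albeverio, R.-Z. Fan, M. Röckner, W. Stannat, A remark on coercive forms and associated semigroups, *Oper. Theory Adv. Appl.* 78 (1995).
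- [BCMR] K. Burdzy, Z.-Q. Chen, D. Marshall, K. Ramanan, Obliquely reflected Brownian motion in nonsmooth planar domains, *Ann. Probab.* 45 (2017), 2971–3037.
- [Ch] Z.-Q. Chen, On reflecting diffusion processes and Skorokhod decompositions, *Probab. Theory Related Fields* 94 (1993).
- [CMP] P.-É. Chaudru de Raynal, S. Menozzi, E. Priola, Weak well-posedness of multidimensional stable driven SDEs in the critical case, arXiv:2001.04211.
- [CZ] Z.-Q. Chen, X. Zhang, Harnack inequalities for nonlocal operators with supercritical drifts and their applications, arXiv:2511.13012.
- [DI] P. Dupuis, H. Ishii, SDEs with oblique reflection on nonsmooth domains, *Ann. Probab.* 21 (1993).
- [DS] C. De Lellis, L. Székelyhidi, The Euler equations as a differential inclusion, *Ann. of Math.* 170 (2009).
- [Ki] B. Kirchheim, *Rigidity and Geometry of Microstructures*, Habilitation thesis, Leipzig, 2003.
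- [Ko] T. Komatsu, On the martingale problem for generators of stable processes with perturbations, *Osaka J. Math.* 21 (1984).
- [KR] W. Kang, K. Ramanan, Characterization of stationary distributions of reflected diffusions, *Ann. Appl. Probab.* 24 (2014).
- [KY] D. Kinzebulatov, C. Yue, Non-local SDEs, critical drifts and local blow-ups, arXiv:2606.02786.
- [Li] G. Lieberman, *Oblique Derivative Problems for Elliptic Equations*, World Scientific, 2013.
- [LS] P.-L. Lions, A.-S. Sznitman, Stochastic differential equations with reflecting boundary conditions, *Comm. Pure Appl. Math.* 37 (1984).
- [Lü] H. Lü, Non-uniqueness for nonlinear Fokker–Planck equations and their associated distribution-dependent SDEs, arXiv:2606.31500.
- [MR] Z.-M. Ma, M. Röckner, *Introduction to the Theory of (Non-Symmetric) Dirichlet Forms*, Springer, 1992.
- [MS] S. Modena, L. Székelyhidi, Non-uniqueness for the transport equation with Sobolev vector fields, *Ann. PDE* 4 (2018).
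- [Na] N. Nadirashvili, Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators, *Ann. Scuola Norm. Sup. Pisa* 24 (1997).
- [Os] Y. Oshima, *Semi-Dirichlet Forms and Markov Processes*, De Gruyter, 2013.
- [Po] E. Poletsky, Holomorphic currents, *Indiana Univ. Math. J.* 42 (1993).
- [Ta] M. Taylor, *Pseudodifferential Operators*, Princeton, 1981.
- [TT] M. Takeda, G. Trutnau, Conservativeness of non-symmetric diffusion processes generated by perturbed divergence forms, arXiv:1007.3900.
- [TW] L. Taylor, R. Williams, Existence and uniqueness of semimartingale reflecting Brownian motions in an orthant, *Probab. Theory Related Fields* 96 (1993).
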